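\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{Subdivisions and unavoidable subgraphs\\ in analytic graphs of uncountable Borel chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ufootnote#1{\let\savedthfn\thefootnote\let\thefootnote\relax
\footnote{#1}\let\thefootnote\savedthfn\addtocounter{footnote}{-1}}

\newcommand{\Ana}{{\it\Sigma}^{1}_{1}}
\newcommand{\Borel}{{\it\Delta}^{1}_{1}}
\newcommand{\Gz}{\mathbb{G}_0}
\newcommand{\Go}{\mathbb{G}_1}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\ic}{\preceq^{\mathrm{inj}}_c}
\newcommand{\ib}{\preceq^{\mathrm{inj}}_B}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\fin}{\hfill$\square$\bigskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

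\begin{document}

\maketitle

\ufootnote{{\it 2020 Mathematics Subject Classification.}~03E15, 05C63, 54H05}
\ufootnote{{\it Keywords and phrases.}~analytic, basis, Borel chromatic number, injective homomorphism, shift graph, subdivision}

\noindent{\bf Abstract.} Kechris, Solecki and Todor\v cevi\'c conjectured that every analytic graph of uncountable Borel chromatic number contains $\Gz$ as a subgraph, and Lecomte refuted this. We prove that every counterexample contains a subdivision of one fixed graph, the graph $\Go$ of Lecomte and Zelen\'y. In particular, the conjecture holds for the graphs omitting some countable topological minor. We also determine the graphs contained in all the analytic graphs of uncountable Borel chromatic number: they are the common subgraphs of $\Gz$ and $\Go$, and there is a greatest one. Finally, we give a compact family of quotients of $\Gz$ which is a basis, answering a question of Kechris and Marks.

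\section{Introduction}

A {\bf digraph} on a set $X$ is a relation $A\subseteq X^2$ containing no pair $(x,x)$. A {\bf graph} is a symmetric digraph, and $s(A):=A\cup A^{-1}$ is the graph associated with $A$. A {\bf path} of length $\ell$ in a graph $G$ is a sequence $(x_i)_{i\leq\ell}$ such that $(x_i,x_{i+1})\in G$ for $i<\ell$. Its {\bf inner vertices} are the $x_i$ with $0<i<\ell$. The {\bf ball} of center $w$ and radius $\rho\in\omega$ consists of the points joined to $w$ by a path of length at most $\rho$. A {\bf homomorphism} from $A$ into $B$ is a map $h$ such that $(h\times h)[A]\subseteq B$.

Our digraphs live on Polish spaces, and we follow [K] for descriptive set theory. We write $A\preceq_c B$, $A\ic B$, $A\ib B$ if there is a homomorphism from $A$ into $B$ which is respectively continuous, continuous and injective, Borel and injective. The last two relations are the definable ways of saying that $A$ is a subgraph of $B$. A set $C$ is {\bf $A$-independent} if $A\cap C^2=\emptyset$. It is {\bf $A$-small} if it can be covered by countably many Borel $A$-independent sets, and {\bf $A$-large} otherwise. We omit $A$ when it is clear. The digraph $A$ has {\bf countable Borel chromatic number} if the whole space is small.\bigskip

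\noindent{\bf Example.} Fix sequences $s_n\in 2^n$ such that every finite binary sequence is extended by some $s_n$. The digraph $\Gz$ on $2^\omega$ consists of the pairs $(s_n0\gamma,s_n1\gamma)$, for $n\in\omega$ and $\gamma\in 2^\omega$. The next result is proved for graphs in [K-S-T], and the same proof applies to digraphs.

\begin{thm}[Kechris, Solecki, Todor\v cevi\'c]\label{kst} An analytic digraph $A$ has uncountable Borel chromatic number if and only if $\Gz\preceq_c A$.\end{thm}

It was conjectured in [K-S-T] that, for graphs, the homomorphism can be taken injective. This was proved there for acyclic graphs and for locally countable graphs (see [L-Mi] for results under related assumptions). Lecomte gave a counterexample in [L]. Lecomte and Zelen\'y [L-Z] then built a digraph $\Go$ which, like $\Gz$, is $\ic$-minimal among the analytic digraphs of uncountable Borel chromatic number, and is incomparable with $\Gz$. They also showed that this class has no finite basis (a {\bf basis} is a subfamily having an element below each member of the class).

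We will use two of their results. They call $(Z,(f_k)_{k\in\omega})$ a {\bf complex situation} if $Z$ is a nonempty Polish space, each $f_k$ is a continuous open map without fixed point between open subsets of $Z$, and the closure of $A^f:=\bigcup_k\mathrm{Graph}(f_k)$ contains the diagonal. Such an $A^f$ has uncountable Borel chromatic number. The following is contained in Theorems 1.7 and 1.8 of [L-Z].

\begin{thm}[Lecomte, Zelen\'y]\label{lz} (a) If $G$ is an analytic graph of uncountable Borel chromatic number, then $A^f\ic G$ for some complex situation $(Z,(f_k))$.\smallskip

(b) Let $(Z,(f_k))$ be a complex situation in which $f_m(f_n(x))=f_m(x)$ whenever $m<n$ and both sides are defined. Then $\Go\ic A^f$.\end{thm}

The failure of the conjecture leaves three natural problems. The second is the Borel form of the classical problem of obligatory subgraphs in uncountably chromatic graphs (see [E-H], [Ha-Ko]). The third was raised by Kechris and Marks (see [K-Ma], and Question (2) in [L-Z]).\bigskip

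\noindent{\bf Questions.} (1) What do the counterexamples to the conjecture have in common?\smallskip

\noindent(2) Which graphs are contained in every analytic graph of uncountable Borel chromatic number?\smallskip

\noindent(3) Does this class have a basis made of continuum many ``reasonably simple'' graphs?\bigskip

We answer the three questions. Although there is no finite basis, the answers to (1) and (2) involve only $\Gz$ and $\Go$. We work with the following presentation of $\Go$.\bigskip

\noindent{\bf Example.} Let $\XX$ be the compact space of all linear orders whose domain is a subset of $\omega$. An element $j$ of $x\in\XX$ is a {\bf record} of $x$ if all the elements preceding $j$ in $x$ are integers greater than $j$. In this case, $g_j(x)$ is the restriction of $x$ to the elements coming after $j$. We set
$$\KK:=\{(x,g_j(x))\mid x\in\XX\wedge j\mbox{ is a record of }x\}.$$
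We will see that $\Go\ic\KK$ and $s(\KK)\ic s(\Go)$.

\begin{defi} Let $B$ be a Borel digraph on $Y$ with $B\cap B^{-1}=\emptyset$, and $G$ be a graph on $X$. We say that $G$ {\bf contains a subdivision of} $B$ if there are a continuous injection $h:Y\rightarrow X$ and a Borel map assigning to each $(y,y')\in B$ an injective $G$-path from $h(y)$ to $h(y')$, in such a way that no inner vertex of one of these paths lies in $h[Y]$ or on another of these paths.\end{defi}

Our main result characterizes the digraphs which do not contain $\Gz$.

\begin{thm}\label{main} Let $A$ be an analytic digraph on a Polish space. The following are equivalent:\smallskip

(a) $\Gz\not\ic A$,\smallskip

(b) for every analytic $B\subseteq A$ of uncountable Borel chromatic number, some ball of $s(B)$ is $B$-large,\smallskip

(c) for every analytic $B\subseteq A$ of uncountable Borel chromatic number, $s(B)$ contains a subdivision of $\KK$.\smallskip

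\noindent In particular, if $A$ has uncountable Borel chromatic number, then $\Gz\ic A$ or $s(A)$ contains a subdivision of $\Go$.\end{thm}

So $\Go$ is, up to subdivision, the only obstruction to the conjecture. Subdivisions cannot be avoided, since there is no finite basis. Note also that a subdivision of $\Go$ may have countable Borel chromatic number, so that the last assertion has no converse. In the next statement, subdivisions have their usual meaning, without any definability requirement.

\begin{cor}\label{classes} Let $G$ be an analytic graph of uncountable Borel chromatic number. Then $s(\Gz)\ic G$ in each of the following cases:\smallskip

(a) every connected component of $G$ is small,\smallskip

(b) $G$ has no odd cycle,\smallskip

(c) $G$ contains no subdivision of the complete graph $K_{\aleph_0}$,\smallskip

(d) for some $n\geq 1$, $G$ contains no subdivision of the complete bipartite graph $K_{n,2^{\aleph_0}}$.\end{cor}

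Acyclic graphs fall under (b), and locally countable graphs under (a). Case (c) covers every graph omitting some countable graph as a minor or as a topological minor, for instance the graphs whose finite subgraphs are planar. It is a Borel counterpart of Halin's theorem [H] that every graph of uncountable chromatic number contains a subdivision of $K_{\aleph_0}$.\bigskip

We turn to Question (2). Let $\Sh$ be the digraph on the space of injective sequences $\sigma\in\omega^\omega$ made of the pairs $(\sigma,\sigma^-)$, where $\sigma^-$ is $\sigma$ without its first term. Our second result says that the analytic graphs of uncountable Borel chromatic number, which have no least element, do have a greatest lower bound.

\begin{thm}\label{inf} Let $H$ be an analytic graph on a Polish space. The following are equivalent:\smallskip

(a) $H\ib G$ for every analytic graph $G$ of uncountable Borel chromatic number,\smallskip

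(b) $H\ib s(\Gz)$ and $H\ib s(\Go)$,\smallskip

(c) $H\ib s(\Sh)$.\end{thm}

The restriction of $s(\Sh)$ to the increasing sequences is the {\bf shift graph} of [K-S-T], where it is shown to have Borel chromatic number $\aleph_0$.

\begin{cor}\label{shift} Let $G$ be an analytic graph of uncountable Borel chromatic number. Then the shift graph is $\ic$-below $G$. In particular, $G$ has a locally finite acyclic Borel subgraph of Borel chromatic number exactly $\aleph_0$.\end{cor}

The answer to Question (3) is obtained by erasing coordinates in $\Gz$. Let $T\subseteq 2^{<\omega}$ be a nonempty tree such that $t0\in T$ whenever $t\in T$. We define $r_T:2^{<\omega}\rightarrow T$ by $r_T(\emptyset):=\emptyset$ and
$$r_T(u\varepsilon):=\begin{cases}r_T(u)\varepsilon&\mbox{if }r_T(u)\varepsilon\in T,\\ r_T(u)0&\mbox{otherwise.}\end{cases}$$
This gives a continuous retraction $r_T:2^\omega\rightarrow[T]$. We call $T$ {\bf admissible} if $r_T(s_n)1\in T$ for each $n$, and we then consider the digraph $\mathbb{G}_T:=(r_T\times r_T)[\Gz]$ on $[T]$. The admissible trees form a compact set, and the full tree gives $\Gz$. Each $\mathbb{G}_T$ becomes compact when the diagonal is added, since the two ends of an edge coming from $s_n$ agree below $n$.

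\begin{thm}\label{basis} Let $A$ be an analytic digraph on a Polish space. Exactly one of the following holds:\smallskip

(a) $A$ has countable Borel chromatic number,\smallskip

(b) $\mathbb{G}_T\ic A$ for some admissible tree $T$.\end{thm}

Thus the $s(\mathbb{G}_T)$ form a basis in the case of graphs.\bigskip

The effective tools that we use come from [K-S-T], and the identity satisfied by the $g_j$ comes from [L] and [L-Z]. Splitting into cases according to whether some ball has large chromatic number is a known device for finite graphs, see [S].

Section 2 collects some facts about small sets. In Section 3 we prove Theorem \ref{basis} and show that $\Gz$ embeds when all balls are small. Section 4 is devoted to $\KK$. Section 5 introduces the finite approximations of a subdivision, and shows how to make their paths disjoint. Theorem \ref{main} and Corollary \ref{classes} are proved in Section 6, and Theorem \ref{inf} and Corollary \ref{shift} in Section 7.

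\section{Some facts about small sets}

We recall the following from Section 6 of [K-S-T]. The pairs $(s_k0t,s_k1t)$ of sequences of length $n$ are the edges of a tree on $2^n$. Consequently, $s(\Gz)$ is acyclic, and two points are in the same connected component exactly when they differ in finitely many coordinates. Every $\Gz$-small set is meager.

\begin{lem}\label{small} Let $A$ be an analytic digraph on a Polish space $X$.\smallskip

(a) An analytic set $C$ is small if and only if $A\cap C^2$ has countable Borel chromatic number. The preimage of a small set under a Borel homomorphism is small.\smallskip

(b) If $A$ is a finite union of digraphs of countable Borel chromatic number, then $A$ has countable Borel chromatic number.\smallskip

(c) Assume that $X$ is large, and let $\pi$ be a Borel map from $X$ into a Polish space such that $\pi(x)=\pi(y)$ for each $(x,y)\in A$. Then some fiber of $\pi$ is large.\end{lem}

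\pf (a) By two applications of the separation theorem, an analytic independent set is contained in a Borel independent set. The first assertion follows, and the second is clear.\smallskip

\noindent(b) Take a common refinement of the finitely many partitions into independent sets.\smallskip

\noindent(c) Let $h$ witness that $\Gz\preceq_c A$. The Borel map $\pi\circ h$ is invariant under finite changes, so it is constant on a comeager set. The corresponding fiber of $\pi$ has a comeager preimage under $h$, and is therefore large by (a).\fin

\noindent{\bf Notation.} We refer to [M] for effective descriptive set theory. Assume that $X$ is recursively presented and that $G$ is a $\Ana$ graph on $X$. If $z$ is a finite tuple of points of $X$, then $K(z)$ denotes the set of points which belong to no independent $\Borel(z)$ set.

\begin{lem}\label{kernel} The relation $x\in K(z)$ is $\Ana$ in $(z,x)$. A $\Ana(z)$ set is large if and only if it meets $K(z)$.\end{lem}

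\pf The first assertion follows from the usual coding of the $\Borel(z)$ sets, independence being a ${\it\Pi}^1_1$ property of the codes. The complement of $K(z)$ is small, so a large set meets $K(z)$. Conversely, let $C$ be a small $\Ana(z)$ set. By the effective form of Theorem \ref{kst} (see Section 6 of [K-S-T]), $G\cap C^2$ has a $\Borel(z)$ coloring with countably many colors. So $C$ is a union of independent $\Ana(z)$ sets. By effective separation, each of them is contained in an independent $\Borel(z)$ set, and $C$ misses $K(z)$.\fin

\section{The basis, and the case of small balls}

\noindent{\bf Notation.} Given finite binary sequences $p_n,q_n$, we define $e:2^{<\omega}\rightarrow 2^{<\omega}$ by $e(\emptyset):=\emptyset$ and
$$e(u\varepsilon):=e(u)p_n\varepsilon q_n\quad\mbox{for }u\in 2^n.$$
We always choose $p_n$ so that $e(s_n)p_n$ is one of the $s_k$, which is possible by the choice of $(s_k)$. The induced map $e:2^\omega\rightarrow 2^\omega$ is then a continuous homomorphism from $\Gz$ into itself. Similarly, for each $\gamma\in 2^\omega$, the map $u\mapsto e(u)\gamma$ sends the edges of the tree on $2^n$ to edges of $\Gz$.\bigskip

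\noindent{\bf Proof of Theorem \ref{basis}.} If $T$ is admissible, then $r_T(s_n0)\neq r_T(s_n1)$ for each $n$. So $\mathbb{G}_T$ is a digraph and $\Gz\preceq_c\mathbb{G}_T$, which shows that (a) and (b) are incompatible.

Assume that (a) fails, and let $h$ witness that $\Gz\preceq_c A$. For $u,w\in 2^n$, we write $u\approx w$ if $h(e(u)\gamma)=h(e(w)\gamma)$ for all $\gamma$. We choose the $q_n$ in such a way that
$$u\not\approx w\ \Rightarrow\ h[N_{e(u)}]\cap h[N_{e(w)}]=\emptyset.$$
To get $q_n$, we start with $q=\emptyset$ and consider in turn all the pairs $a,b$ of sequences of the form $e(u)p_n\varepsilon$. If $h(aq\gamma)\neq h(bq\gamma)$ for some $\gamma$, then we extend $q$ along $\gamma$ until $h[N_{aq}]$ and $h[N_{bq}]$ are disjoint. Otherwise we do nothing. Both outcomes persist when $q$ is extended.

Note that $u\approx w$ implies $u\varepsilon\approx w\varepsilon$, and that $u\not\approx w$ implies $u\varepsilon\not\approx w\delta$ for all $\varepsilon,\delta\in 2$. So a $\approx$-class $C\subseteq 2^n$ gives rise either to the two classes $C0$ and $C1$, or to the single class $C0\cup C1$. Let $T$ be the set of the lexicographically least elements of the classes. By induction on the length, $T$ is a tree closed under $t\mapsto t0$, and $r_T(u)$ is the least element of the class of $u$. As $A$ is irreflexive, $s_n0\not\approx s_n1$, so that $T$ is admissible.

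Since $u\approx r_T(u)$ for each $u$, we get $h\circ e\circ r_T=h\circ e$ by continuity. Thus the restriction of $h\circ e$ to $[T]$ is a homomorphism from $\mathbb{G}_T$ into $A$. It is injective, since distinct elements of $T\cap 2^n$ are inequivalent.\fin

\begin{thm}\label{balls} Let $A$ be an analytic digraph of uncountable Borel chromatic number. If every ball of $s(A)$ is small, then $\Gz\ic A$.\end{thm}

\pf Let $h$ be as above. We choose $p_n,q_n$ so that, for each $n$, the sets $h[N_{e(u)}]$ with $u\in 2^n$ are pairwise disjoint. Then $h\circ e$ will be as required. Assume that this has been done at level $n$. We set $\varphi_u(\gamma):=h(e(u)\gamma)$ for $u\in 2^n$, and
$$H:=\{(p0\delta,p1\delta)\mid\delta\in 2^\omega\wedge\exists k\ \ e(s_n)p=s_k\}.$$
This is a copy of the restriction of $\Gz$ to $N_{e(s_n)}$, so it has uncountable Borel chromatic number. It is enough to find $(p0\delta,p1\delta)\in H$ such that $\varphi_u(p0\delta)\neq\varphi_u(p1\delta)$ for every $u\in 2^n$. Indeed, we can then take $p_n:=p$, and for $q_n$ a long enough initial segment of $\delta$.

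Suppose that there is no such pair. Then $H$ is the union of the finitely many Borel digraphs
$$H_u:=\{(\gamma,\gamma')\in H\mid\varphi_u(\gamma)=\varphi_u(\gamma')\}.$$
By Lemma \ref{small}.(b), one of them, say $H_u$, has uncountable Borel chromatic number. By Lemma \ref{small}.(c), there is $w$ such that $\Phi:=\varphi_u^{-1}(\{w\})$ is $H_u$-large, hence $H$-large. As $\varphi_{s_n}$ is a continuous homomorphism from $H$ into $A$, the set $\varphi_{s_n}[\Phi]$ is $A$-large. On the other hand, $s_n$ and $u$ are joined by a path in the tree on $2^n$. So, for each $\gamma\in\Phi$, an $s(A)$-path of length less than $2^n$ joins $\varphi_{s_n}(\gamma)$ to $\varphi_u(\gamma)=w$. Thus some ball is large, a contradiction.\fin

\section{The combinatorics of $\KK$}

\noindent{\bf Notation.} A {\bf word} is a finite injective sequence of integers. We identify it with the corresponding finite element of $\XX$. If $u$ is a nonempty word, then $u^-$ is obtained by deleting its first letter, and we say that $u$ is a {\bf child} of $u^-$. Let $W_n$ be the finite set of words whose letters are less than $n$. For $x\in\XX$, we denote by $\pi_n(x)\in W_n$ the restriction of $x$ to the integers less than $n$. The space $\XX$ is the inverse limit of the $W_n$. Note that
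$$W_{n+1}=W_n\cup\{anv\mid av\in W_n\},$$
where $anv$ is the concatenation of the word $a$, the letter $n$ and the word $v$.

The set of records of $x$ is $R(x)$. For a word $iu$ with first letter $i$, we have
\begin{equation}\label{rec}R(iu)=\{i\}\cup\{j\in R(u)\mid j<i\},\end{equation}
with $g_i(iu)=u$, and $g_j(iu)=g_j(u)$ for the other records $j$. In particular, if $av\in W_n$, then $R(nv)=\{n\}\cup R(v)$, and $R(anv)=R(av)$ when $a\neq\emptyset$.

The {\bf label} of an edge $\{x,g_j(x)\}$ of $s(\KK)$ is $j$. It is the least integer belonging to exactly one of the two ends.

\begin{lem}\label{K} Let $x\in\XX$ and $j<n$.\smallskip

(a) $j\in R(x)$ if and only if $j\in R(\pi_n(x))$, and then $\pi_n(g_j(x))=g_j(\pi_n(x))$.\smallskip

(b) Assume that $n\in R(x)$. Then $j\in R(x)$ if and only if $j\in R(g_n(x))$, and then $g_j(g_n(x))=g_j(x)$.\smallskip

(c) $\Go\ic\KK$.\smallskip

(d) $s(\KK)$ contains $K_{\aleph_0}$, and $K_{m,2^{\aleph_0}}$ for each $m\in\omega$.\end{lem}

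\pf (a) and (b). In both cases we only delete integers greater than $j$. In (b), the deleted integers form an initial segment of $x$.\smallskip

\noindent(c) By (a), $g_j$ is continuous with clopen domain. If $u=ajv\in W_n$ and $j\in R(u)$, then $g_j$ maps $\pi_n^{-1}(\{u\})$ onto $\pi_n^{-1}(\{v\})$: a point $y$ of the latter set is the image of the order obtained by putting $aj$ in front of $y$. So $g_j$ is open. It has no fixed point, and $(nu,u)\in\KK\cap\pi_n^{-1}(\{u\})^2$ for each $u\in W_n$. Thus $(\XX,(g_j))$ is a complex situation, and Theorem \ref{lz}.(b) applies by (b).\smallskip

\noindent(d) The decreasing words $d_i:=(i-1,\dots,1,0)$, for $i\in\omega$, are pairwise adjacent. Each of the continuum many orders having $d_m$ as a final segment is adjacent to $d_0,\dots,d_{m-1}$.\fin

\begin{lem}\label{labels} (a) Let $j\in\omega$, $y\in\XX$ and $L:=g_j^{-1}(\{y\})$. Consider an edge of label at least $j$ with an end in $L$. Either its label is greater than $j$ and both its ends are in $L$, or its label is $j$ and its other end is $y$.\smallskip

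(b) Each label occurs only finitely many times along an injective infinite path of $s(\KK)$.\end{lem}

\pf (a) If the label is greater than $j$, we apply Lemma \ref{K}.(b). If it is $j$, we note that the elements of $L$ contain $j$, so they are not in the range of $g_j$.\smallskip

\noindent(b) Consider an injective path whose labels are at least $j$, and an edge $\{x,y\}$ of this path with $y=g_j(x)$. The part of the path lying on the side of $x$ avoids $y$. By (a), it stays in $g_j^{-1}(\{y\})$ and has no edge of label $j$. So the label $j$ occurs at most twice on such a path. We conclude by induction on $j$: the finitely many edges of label less than $j$ cut an arbitrary injective path into finitely many paths of the previous kind.\fin

\section{The lemma making the paths disjoint}

In this section and in the next one, $G$ is an analytic graph on a Polish space $X$, on which we fix a complete metric. After relativizing to a parameter, we may assume that $X$ is recursively presented and that $G$ is the projection of a ${\it\Pi}^0_1$ set $E\subseteq X^2\times\omega^\omega$.\bigskip

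\noindent{\bf Notation.} A {\bf walk} of length $\ell\geq 1$ is a path $(x_i)_{i\leq\ell}$ together with {\bf witnesses} $\beta_i\in\omega^\omega$ such that $(x_i,x_{i+1},\beta_i)\in E$ for $i<\ell$. The walks of length $\ell$ form a closed subset of $X^{\ell+1}\times(\omega^\omega)^\ell$.

Let $u$ be a word. A {\bf $u$-fan} $f$ consists of a point $c(f)$, its {\bf center}, and of an injective walk starting at $c(f)$ for each index $j\in R(u)$. Two of these walks may have no common vertex other than $c(f)$. The last vertex of the walk of index $j$ is $z_j(f)$, and $z(f):=(z_j(f))_{j\in R(u)}$ is the tuple of the {\bf ends} of $f$. The {\bf body} of $f$ is the set of its vertices which are not ends. An $\emptyset$-fan is just a point.

Let $W$ be a finite set of words containing $\emptyset$ and closed under $u\mapsto u^-$. A family $(f_u)_{u\in W}$, where $f_u$ is a $u$-fan, is {\bf coherent} if $z_j(f_u)=c(f_{g_j(u)})$ for all $u\in W$ and $j\in R(u)$. We say that an $iu$-fan $f'$ {\bf matches} a $u$-fan $f$ if $z_i(f')=c(f)$, and $z_j(f')=z_j(f)$ for the other records $j$ of $iu$. By (\ref{rec}), a family is coherent if and only if $f_u$ matches $f_{u^-}$ for each $u\neq\emptyset$.

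\begin{defi}\label{cond} A {\bf condition} on $W$ is a family $(Q_u)_{u\in W}$, where $Q_u$ is a $\Ana$ set of $u$-fans in which the length of a walk depends only on its index, such that\smallskip

(1) $c(f)\in K(z(f))$ for each $f\in Q_u$,\smallskip

(2) for all $u$, $z$ and $p\in X$, the set $\{c(f)\mid f\in Q_u\wedge z(f)=z\wedge p\mbox{ is in the body of }f\}$ is small,\smallskip

(3) there is a coherent family in $\prod_{u\in W}Q_u$.\smallskip

\noindent A family as in (3) is a {\bf realization}. The condition is {\bf separated} if, for each $u$, no point is both the center of a fan of $Q_u$ and a vertex other than the center in a fan of $Q_u$.\end{defi}

Clause (2) says that a single vertex cannot block the fans of a large set of centers. It passes to subsets, and is what allows us to make the paths disjoint.

\begin{lem}\label{disj} Every condition has a realization whose bodies are pairwise disjoint.\end{lem}

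\pf We define $Q^*_u\subseteq Q_u$, starting with the longest words. A fan $f\in Q_u$ is in $Q^*_u$ if, for each child $u'\in W$ of $u$, some fan of $Q^*_{u'}$ matches $f$. These sets are $\Ana$. They contain the fans of any realization, so $Q^*_\emptyset$ is not empty.

We now choose $f_u\in Q^*_u$ one at a time, by increasing length of $u$, starting with any $f_\emptyset\in Q^*_\emptyset$. Let $u\neq\emptyset$, and let $F$ be the finite union of the bodies already chosen. Matching $f_{u^-}$ means having a prescribed tuple $z$ of ends. The set
$$C:=\{c(f)\mid f\in Q^*_u\wedge z(f)=z\}$$
is $\Ana(z)$. It is nonempty since $f_{u^-}\in Q^*_{u^-}$, and contained in $K(z)$ by (1). By Lemma \ref{kernel}, it is large. By (2), the centers of the fans of $Q_u$ which have ends $z$ and whose body meets $F$ form a small set. We pick $x\in C$ outside this set, and take for $f_u$ any fan of $Q^*_u$ with center $x$ and ends $z$.\fin

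\section{The construction of the subdivision}

We consider the following assumption on $G$.\medskip

\noindent$(*)$ {\it $X$ is large and, for each large analytic set $C$, some ball of the graph $G\cap C^2$ is large.}

\begin{lem}\label{ext} Assume $(*)$. Every separated condition on $W_n$ can be extended to a condition on $W_{n+1}$ with the following property: each fan of $Q_u$, once its walk of index $n$ is deleted if it has one, belongs to $Q_{\pi_n(u)}$. If radius one always suffices in $(*)$, then the walks of index $n$ can be taken of length one.\end{lem}

\pf We treat the words $v\in W_n$ one after the other. When treating $v$, we add all the words $anv$ with $av\in W_n$, without changing the sets already defined. The current set of words remains closed under $u\mapsto u^-$.

Let $P$ be the set of the fans $f_v$ occurring in a realization of the current condition. This is a nonempty $\Ana$ subset of $Q_v$. For each tuple $z$ indexed by $R(v)$, we set
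$$C(z):=\{c(f)\mid f\in P\wedge z(f)=z\}.$$
This set is $\Ana(z)$ and contained in $K(z)$, so it is large whenever it is nonempty. By $(*)$, there is a least $\rho$ such that, {\it for some $z$}, the graph $G\cap C(z)^2$ has a large ball of radius $\rho$. As singletons are small, $\rho\geq 1$.

Let $Q_{nv}$ be the set of the fans obtained as follows. We take $f\in P$, with center $x$ and ends $z$. We add to it, with index $n$, an injective walk of length $\rho$ from $x$ to some $w$, all of whose vertices are in $C(z)$, and we require that $x\in K(z,w)$. The vertices of the new walk are centers of fans of $Q_v$. Since the initial condition is separated, the new walk meets the old ones only at $x$, and we do get an $nv$-fan. The set $Q_{nv}$ is $\Ana$ and satisfies (1). For $a\neq\emptyset$, we set $Q_{anv}:=Q_{av}$, which makes sense since $R(anv)=R(av)$.

Let us check (2) for $Q_{nv}$. Fix the ends $(z,w)$ and a point $p$. The centers of the fans having $p$ in the body of their old part form a small set, by (2) for $Q_v$. If $p$ is an inner vertex of the new walk, then the center lies in the ball of center $p$ and radius $\rho-1$ of $G\cap C(z)^2$. This ball is small, by the minimality of $\rho$.

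It remains to check (3). Choose $z$ and $w$ such that the ball of center $w$ and radius $\rho$ of $G\cap C(z)^2$ is large. Note that $w\in C(z)$. The ball with the same center and radius $\rho-1$ is small. So the $\Ana(z,w)$ set of the points joined to $w$ by an injective path of length exactly $\rho$ in $C(z)$ is large, and contains some $x\in K(z,w)$. As $w,x\in C(z)$, the current condition has realizations $(f_u)$ and $(f'_u)$ such that
$$c(f_v)=w,\qquad c(f'_v)=x,\qquad z(f_v)=z(f'_v)=z.$$
We keep $f_u$ for the old words. We let $f_{nv}\in Q_{nv}$ be $f'_v$ together with a walk from $x$ to $w$ as above, and set $f_{anv}:=f'_{av}$ for $a\neq\emptyset$. Then $f_{nv}$ matches $f_v$. If $a\neq\emptyset$, then $n$ is not a record of $anv$, and $f_{anv}$ matches $f_{a^-nv}$ because $f'_{av}$ matches $f'_{a^-v}$. So the new family is a realization.\fin

\begin{thm}\label{constr} Assume $(*)$. Then $G$ contains a subdivision of $\KK$. If radius one always suffices in $(*)$, then $s(\KK)\ic G$.\end{thm}

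\pf We build separated conditions $(Q^n_u)_{u\in W_n}$, starting with $Q^0_\emptyset:=K(\emptyset)$, which is nonempty since $X$ is large.

Given the condition at level $n-1$, we extend it to $W_n$ by Lemma \ref{ext}. Lemma \ref{disj} provides a realization $(f^n_u)_{u\in W_n}$ with pairwise disjoint bodies. Each vertex of this realization lies in exactly one body, since the ends are centers. We surround these finitely many vertices with basic open sets of diameter at most $2^{-n}$ having pairwise disjoint closures. We also surround each witness with a basic open set of diameter at most $2^{-n}$. Let $Q^n_u$ consist of the fans of the extended condition each of whose coordinates lies in the open set chosen for the corresponding coordinate of $f^n_u$. This is a separated condition, realized by $(f^n_u)$.

Let $x\in\XX$. If $m\geq n\geq 1$, then $f^m_{\pi_m(x)}$, deprived of its walks of index at least $n$, belongs to $Q^n_{\pi_n(x)}$. So the centers of the fans $f^n_{\pi_n(x)}$ converge to a point $h(x)$. Similarly, if $j\in R(x)$, then their walks of index $j$, for $n>j$, have the same length and converge to a walk. Let $p_j(x)$ be the underlying $G$-path. The convergence is uniform, so $h$ is continuous and $p_j$ is continuous on the domain of $g_j$, with locally constant length.

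The path $p_j(x)$ starts at $h(x)$. It ends at $h(g_j(x))$ since, by coherence and Lemma \ref{K}.(a),
$$z_j\big(f^n_{\pi_n(x)}\big)=c\big(f^n_{\pi_n(g_j(x))}\big)\quad\mbox{for }n>j.$$

Finally, consider two different places, each being either the center attached to some $x\in\XX$, or the $i$-th inner vertex of some $p_j(x)$. For $n$ large enough, they correspond to different vertices of the realization $(f^n_u)$. Indeed, these vertices are in different bodies if the two points of $\XX$ are different, and at different positions in the same body otherwise. The two limit points lie in the closures of the open sets chosen for these vertices, so they are distinct. Thus $h$ and the $p_j$ form a subdivision of $\KK$. Under the last assumption, all the paths have length one.\fin

\noindent{\bf Proof of Theorem \ref{main}.} (a) $\Rightarrow$ (b) We apply Theorem \ref{balls} to $B$.\smallskip

\noindent(b) $\Rightarrow$ (c) Let $C$ be a $B$-large analytic set. By Lemma \ref{small}.(a), we can apply (b) to $B\cap C^2$. This gives a ball of $s(B)\cap C^2$ which is $(B\cap C^2)$-large, hence $B$-large. So $s(B)$ satisfies $(*)$, and Theorem \ref{constr} applies.\smallskip

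\noindent(c) $\Rightarrow$ (a) If $h$ witnesses that $\Gz\ic A$, then $B:=(h\times h)[\Gz]$ has uncountable Borel chromatic number and $s(B)$ is acyclic. But $s(\KK)$ has cycles.\smallskip

For the last assertion, a subdivision of $\KK$ restricts to a subdivision of $\Go$, by Lemma \ref{K}.(c).\fin

\noindent{\bf Proof of Corollary \ref{classes}.} In case (a), all the balls are small. In case (b), the points joined to a given $w$ by a path of a given length form an analytic independent set, so the balls are small again. In both cases Theorem \ref{balls} applies. Cases (c) and (d) follow from Theorem \ref{main} and Lemma \ref{K}.(d).\fin

The construction also gives another proof of the minimality of $s(\Go)$ established in [L-Z], and justifies our use of $\KK$ in place of $\Go$.

\begin{cor} Let $G$ be an analytic graph of uncountable Borel chromatic number such that $G\ib s(\KK)$. Then $s(\KK)\ic G$. In particular, $s(\KK)\ic s(\Go)$.\end{cor}

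\pf Let $b$ witness that $G\ib s(\KK)$, and let $C$ be a large analytic set. For $j\in\omega$ and $u\in W_{j+1}$ with $j\in R(u)$, let $C_{j,u}$ be the analytic set of the $x\in C$ such that $\pi_{j+1}(b(x))=u$ and $x$ has a neighbor $y\in C$ with $b(y)=g_j(b(x))$. Each edge of $G\cap C^2$ has an end in one of these countably many sets. If they were all small, then $C$ would be the union of a small set and an analytic independent set. So some $C_{j,u}$ is large.

The edges of $G\cap C_{j,u}^2$ are sent by $b$ to edges of label greater than $j$. By Lemma \ref{K}.(b), $g_j\circ b$ takes the same value at their two ends. By Lemma \ref{small}.(c), $g_j\circ b$ is constant on a large subset of $C_{j,u}$. As $b$ is injective, all the points of this subset are adjacent to the same $y\in C$. So $(*)$ holds with radius one.\fin

\section{The greatest lower bound}

\begin{lem}\label{lower} Let $G$ be an analytic graph of uncountable Borel chromatic number on $X$. There is a continuous injection $h:\XX\rightarrow X$ such that $\big(h(x),h(g_j(x))\big)\in G$ whenever $j$ is the first element of $x$.\end{lem}

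\pf By Theorem \ref{lz}.(a), we may replace $G$ with $A^f$, where $(Z,(f_k))$ is a complex situation. Consider a finite set $W$ of words closed under $u\mapsto u^-$, pairwise disjoint open sets $(U_u)_{u\in W}$, and integers $k(u)$, for $u\neq\emptyset$, such that $U_u$ is contained in the domain of $f_{k(u)}$. A {\bf solution} is a family of points $y_u\in U_u$ such that $f_{k(u)}(y_u)=y_{u^-}$ for $u\neq\emptyset$.

The set $V_v$ of the values taken at $v$ by the solutions is open. Indeed, starting with the longest words, let $U'_u$ be the intersection of $U_u$ with the sets $f_{k(u')}[U'_{u'}]$, where $u'\in W$ is a child of $u$. These sets are open, $V_\emptyset=U'_\emptyset$, and $V_u=U'_u\cap f_{k(u)}^{-1}(V_{u^-})$ for $u\neq\emptyset$.

We build such data on each $W_n$, always having a solution, and starting with $U_\emptyset:=Z$. To pass from $W_n$ to $W_{n+1}$, we treat the words $v\in W_n$ one after the other, adding the words $anv$ with $av\in W_n$. As $V_v$ is a nonempty open set, there are $k$ and $y\in V_v$ with $f_k(y)\in V_v$. Take solutions $(y_u)$ and $(y'_u)$ of the current data with $y_v=f_k(y)$ and $y'_v=y$. We set
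$$y_{anv}:=y'_{av},\qquad k(nv):=k,\qquad k(anv):=k(av)\mbox{ if }a\neq\emptyset.$$
The enlarged family $(y_u)$ satisfies the required equations, and it is injective. Indeed, the new point $y_{anv}$ lies in $U_{av}$, so it could only coincide with $y_{av}$. But the same composition of maps sends these two points to $y$ and $f_k(y)$ respectively, and $f_k$ has no fixed point. We now replace the open sets with pairwise disjoint open neighborhoods of the $y_u$, of diameter at most $2^{-n}$. We require the closure of the new $U_u$ to be contained in the old $U_u$, or in the old $U_{av}$ if $u=anv$ has just been added, and also in the domain of $f_{k(u)}$ if $u\neq\emptyset$.

Let $(U^n_u)_{u\in W_n}$ be the sets obtained at level $n$. For $x\in\XX$, let $h(x)$ be the only point of $\bigcap_nU^n_{\pi_n(x)}$. The map $h$ is continuous and injective. Assume that $j$ is the first element of $x$. For $n>j$, the integer $k:=k(\pi_n(x))$ does not depend on $n$, and $\pi_n(x)^-=\pi_n(g_j(x))$. The solutions provide points $y_n\rightarrow h(x)$ with $f_k(y_n)\rightarrow h(g_j(x))$. As $h(x)$ is in the domain of $f_k$, we get $f_k(h(x))=h(g_j(x))$.\fin

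\begin{lem}\label{upper} Let $H$ be a graph on a Polish space $Y$ with $H\ib s(\Gz)$ and $H\ib s(\KK)$. Then $H\ib s(\Sh)$.\end{lem}

\pf Let $a:Y\rightarrow 2^\omega$ and $b:Y\rightarrow\XX$ be witnesses. We may assume that $H$ is the intersection of the preimages of $s(\Gz)$ and $s(\KK)$. Then $H$ is Borel, acyclic and locally countable. We give to each edge of $H$ the label of its image under $b$.

We first orient $H$. In each connected component $C$, we define nonempty connected sets $C=C_0\supseteq C_1\supseteq\cdots$ such that the edges inside $C_j$ have labels at least $j$. If $C_j$ has no edge of label $j$, then $C_{j+1}:=C_j$. Otherwise,
$$C_{j+1}:=\{y\in C_j\mid j\notin R(b(y))\}.$$
In this case, each edge of label $j$ in $C_j$ has exactly one end in $C_{j+1}$. So $C_{j+1}$ is nonempty and has no such edge. It is connected: by Lemma \ref{labels}.(a), the image under $b$ of a path of $C_j$ can enter and leave a set $g_j^{-1}(\{x\})$ only through $x$, so an injective path between two points of $C_{j+1}$ stays in $C_{j+1}$.

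A point of $\bigcap_jC_j$, if there is one, is called a {\bf root}. If $y\in C$ is not a root, we choose $j$ with $y\notin C_j$, and let $\phi(y)$ be the neighbor of $y$ on the shortest path from $y$ to $C_j$. This does not depend on $j$, since $C$ is a tree and the $C_j$ are connected and decreasing. An edge of $C$ is not contained in $C_j$ for $j$ large, so it has the form $\{y,\phi(y)\}$. Each forward orbit of $\phi$ is an injective path, since its first steps approach $C_j$ for $j$ large. It is infinite or stops at a root. The partial map $\phi$ is Borel, since quantifiers over a connected component preserve Borel sets by the Lusin--Novikov theorem.

We now code the orbits. If $y$ is not a root, let $\lambda(y)$ be the label of $\{y,\phi(y)\}$. Let $\nu(y)$ be the number of later edges with this label in the forward orbit of $y$, which is finite by Lemma \ref{labels}.(b). Let $i(y)$ be the unique coordinate at which $a(y)$ and $a(\phi(y))$ differ. We set
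$$\tau(y):=\big(\lambda(y),\nu(y),i(y),a(y)|\lambda(y)\big).$$
For $y\in Y$, let $\sigma(y)$ be the sequence $\tau(y),\tau(\phi(y)),\tau(\phi^2(y)),\dots$ If the orbit stops at a root $y'$, we continue this sequence with $a(y')|0,a(y')|1,\dots$ We identify the disjoint union of the two countable alphabets with $\omega$.

The map $\sigma$ is Borel, and $\sigma(\phi(y))=\sigma(y)^-$. Each sequence $\sigma(y)$ is injective, because $(\lambda,\nu)$ is injective along an orbit. Finally, $\sigma(y)$ gives, for each $k$, the finite set of coordinates at which $a(y)$ and $a(\phi^k(y))$ differ. It also gives arbitrarily long initial segments of the points $a(\phi^k(y))$, since either the orbit reaches a root or $\lambda(\phi^k(y))\rightarrow\infty$. So $\sigma(y)$ determines $a(y)$, and $\sigma$ is injective.\fin

\noindent{\bf Proof of Theorem \ref{inf} and Corollary \ref{shift}.} The implication (a) $\Rightarrow$ (b) is clear, and (b) $\Rightarrow$ (c) follows from Lemmas \ref{K}.(c) and \ref{upper}.

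For (c) $\Rightarrow$ (a), let $\iota(\sigma)\in\XX$ be the range of the injective sequence $\sigma$, ordered by its enumeration. The map $\iota$ is Borel and injective, $\sigma(0)$ is the first element of $\iota(\sigma)$, and $\iota(\sigma^-)=g_{\sigma(0)}(\iota(\sigma))$. So, with $h$ as in Lemma \ref{lower}, $h\circ\iota$ witnesses that $s(\Sh)\ib G$.

If $\sigma$ is increasing, then $\pi_n(\iota(\sigma))$ depends only on the first $n$ terms of $\sigma$. Thus $h\circ\iota$ is continuous on the increasing sequences. The image of the shift graph under this injection is a Borel subgraph of $G$, Borel isomorphic to the shift graph up to isolated vertices. It is therefore locally finite, acyclic, and of Borel chromatic number $\aleph_0$.\fin

\section{References}

\noindent[E-H]\ \ P. Erd\H{o}s and A. Hajnal, On chromatic number of graphs and set-systems, {\it Acta Math. Acad. Sci. Hungar.} 17 (1966), 61--99

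\noindent[Ha-Ko]\ \ A. Hajnal and P. Komj\'ath, What must and what need not be contained in a graph of uncountable chromatic number?, {\it Combinatorica} 4 (1984), 47--52

\noindent[H]\ \ R. Halin, Unterteilungen vollst\"andiger Graphen in Graphen mit unendlicher chromatischer Zahl, {\it Abh. Math. Sem. Univ. Hamburg} 31 (1967), 156--165

\noindent[K]\ \ A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer-Verlag, 1995

\noindent[K-Ma]\ \ A. S. Kechris and A. S. Marks, {\it Descriptive Graph Combinatorics}, preliminary version, 2020

\noindent[K-S-T]\ \ A. S. Kechris, S. Solecki and S. Todor\v cevi\'c, Borel chromatic numbers, {\it Adv. Math.} 141 (1999), 1--44

\noindent[L]\ \ D. Lecomte, On minimal non potentially closed subsets of the plane, {\it Topology Appl.} 154 (2007), 241--262

\noindent[L-Mi]\ \ D. Lecomte and B. D. Miller, Basis theorems for non-potentially closed sets and graphs of uncountable Borel chromatic number, {\it J. Math. Log.} 8 (2008)

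\noindent[L-Z]\ \ D. Lecomte and M. Zelen\'y, Analytic digraphs of uncountable Borel chromatic number under injective definable homomorphism, arXiv:1811.04738 (2018)

\noindent[M]\ \ Y. N. Moschovakis, {\it Descriptive Set Theory}, North-Holland, 1980

\noindent[S]\ \ A. D. Scott, Induced trees in graphs of large chromatic number, {\it J. Graph Theory} 24 (1997), 297--311

\end{document}
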